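\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\def\C{{\mathbb C}}
\def\Gr{{\rm Gr}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\newcommand\br[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{theorem}{section}

\begin{document}
\title{Amplituhedron forms and Stanley--Reisner rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tree amplitudes of $N=4$ super Yang--Mills theory are usually computed by triangulating the amplituhedron. We show that every tree amplitude is the volume polynomial of an explicit Stanley--Reisner quotient of the coordinate ring of a Grassmannian. We also show that the amplitude is the inverse of a matrix of polynomials, and we compute its determinant.
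\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Write $\Gr(k,n)$ for the complex Grassmannian. A surjection $Z:\C^n\to\C^{k+4}$ induces a rational map $Z_\Gr:\Gr(k,n)\to\Gr(k,k+4)$. When $Z$ is positive, the image of the totally nonnegative Grassmannian is the tree {\it amplituhedron} of Arkani-Hamed and Trnka \cite{AT}. Lam \cite{Lam} used Schubert calculus on the fibers of $Z_\Gr$ to compute the degree of this map on each $4k$-dimensional positroid cell. The cells produced by the BCFW recursion \cite{BCFW,ABCCT} have degree one, and Even-Zohar, Lakrec and Tessler \cite{ELT} proved that they triangulate the amplituhedron. The sum of their canonical forms is the {\it amplituhedron form}, which encodes the $n$-particle N$^k$MHV tree amplitude.

A central problem of the subject is to describe this form without a triangulation, ideally as the volume of a dual object \cite{AT,AHT,ABL}. For $k=1$ the amplituhedron is a cyclic polytope, and the answer has two parts:
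\begin{enumerate}
\item
The amplitude is the volume of the dual polytope \cite{Hod}.
\item
This volume is determined by linear algebra. The Stanley--Reisner ring of the polytope, modulo four linear forms, is one-dimensional in degree four, and the volume polynomial is a linear functional on this line \cite{PK,Tim}.
\end{enumerate}
For general $k$ no dual object is known. Triangulation-free approaches through symmetries \cite{FLOP} and through the fibers of $Z_\Gr$ \cite{MMP} reach $k=1$ and its parity conjugate $k=n-5$.

In this paper we prove the analogue of (2) for all $k$ and $n$. Fix $1\le k\le n-4$ and a surjection $z:\C^n\to\C^4$. Its columns are the {\it momentum twistors}, and we write $\br{a,b,c,d}$ for its maximal minors. Let $W=\ker z$. If $z$ is $Z$ modulo a $k$-plane $Y$, then $\Gr(k,W)$ is the closure of the fiber of $Z_\Gr$ over $Y$. The tree amplitude $A_{n,k}(z)$, defined in Section \ref{sec:bcfw}, is a linear functional on the quartic forms on $\Gr(k,W)$. Its values on products $\Delta_{I_1}\Delta_{I_2}\Delta_{I_3}\Delta_{I_4}$ of Pl\"ucker coordinates are the component amplitudes.

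Consider the $n$-gon with edges $\{i,i+1\}$, indices being taken modulo $n$. A {\it chord} is a pair of distinct edges, and its {\it support} is their union. Two chords {\it cross} if their four edges are distinct and alternate around the polygon. A {\it diagram} is a list of $k$ pairwise noncrossing chords, with repetitions allowed. A {\it transversal} of a list of $k$ sets is a $k$-element set obtained by choosing one element from each. Call a monomial $\Delta_{I_1}\cdots\Delta_{I_d}$ {\it nonplanar} if there is no diagram whose supports have all of $I_1,\ldots,I_d$ as transversals. We define the graded ring
$$
R_{n,k}(z)=\C[\Gr(k,W)]\,/\,(\text{nonplanar monomials}).
$$
For $k=1$, Gale's evenness condition shows that this is the ring in (2).

\begin{theorem}\label{thm:main}
For general $z$, the degree four part of $R_{n,k}(z)$ is one-dimensional. The amplitude $A_{n,k}(z)$ is the unique linear functional on it satisfying
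\begin{equation}\label{eq:norm}
A_{n,k}\bigl(\Delta_{[1,k]}\Delta_{[2,k+1]}\Delta_{[3,k+2]}\Delta_{[4,k+3]}\bigr)=\prod_{i=1}^k\frac1{\br{i,i+1,i+2,i+3}}.
\end{equation}
\end{theorem}

That a functional descends from $\Gr(k,n)$ to $\Gr(k,W)$ is the supersymmetry Ward identity (compare \cite{EFK}). So supersymmetry and a list of vanishing components determine the amplitude up to scale, {\it at a single kinematic point}. Earlier characterizations, such as \cite{BCFW,KS}, use the behavior of the amplitude at its singularities as $z$ varies.

Multiplication of quadrics turns $A_{n,k}$ into a symmetric bilinear form on the quadrics on $\Gr(k,W)$. Its size is the Narayana number $\frac1{n-3}\binom{n-3}{k}\binom{n-3}{k+1}$.

\begin{theorem}\label{thm:inverse}
The determinant of $A_{n,k}$ is a nonzero constant divided by an explicit product of powers of the brackets $\br{i,i+1,j,j+1}$. The inverse of $A_{n,k}$ has no poles: it is given by polynomials of degree $k$ in the brackets.
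\end{theorem}

The inverse is in turn characterized by its zeros (Theorem \ref{thm:det}), which gives a second description of the amplitude without a triangulation. Theorem \ref{thm:inverse} resembles Varchenko's determinant formula \cite{Var}, and the fact that biadjoint scalar amplitudes invert the KLT kernel \cite{CHY}.

Our diagrams are the Wilson loop diagrams of \cite{MS,BMS}, whose matroids were studied in \cite{AM}. That the amplitude vanishes on nonplanar monomials can be read off from the expansion in \cite{MS,BMS}; the content of Theorem \ref{thm:main} is the converse. Our only input from physics is the cyclic symmetry of the amplitude. We do not construct a dual amplituhedron as a semialgebraic set. Other open points are listed in Section \ref{sec:other}.

\section{Polygons and the BCFW recursion}\label{sec:bcfw}
Let $E=\C^n$, with basis $e_i$ and coordinates $c_i$, and put $N=n-4=\dim W$. For vectors in $E$ we write $\br{a,b,c,d}=\det(z(a),z(b),z(c),z(d))$, abbreviating $e_i$ to $i$. For a cyclic interval $[a,b]$, let $W_{[a,b]}$ be the space of vectors of $W$ supported on $[a,b]$.

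Let $F\subseteq E$ be a subspace. We represent a $k$-plane in $F$ by a decomposable vector $C\in\Lambda^kF$, write $C^d=C^{\otimes d}$, and let $S_{d,k}(F)$ be the span of all the $C^d$. It is dual to the space of forms of degree $d$ on $\Gr(k,F)$. For even $d$, the rule $C^dD^d=(C\wedge D)^d$ makes $\bigoplus_kS_{d,k}(F)$ a commutative algebra. The inclusions $S_{4,k}(F)\subseteq S_{2,k}(F)\otimes S_{2,k}(F)$ respect products. We set
$$
S=S_{2,k}(W),
$$
and regard elements of $S_{4,k}(W)$ as symmetric linear maps $S^*\to S$. The dimension of $S$ is the number of semistandard tableaux with $k$ rows, two columns and entries at most $N$, namely
$$
M(N,k)=\frac1{N+1}\binom{N+1}k\binom{N+1}{k+1}.
$$
With the convention $M(-1,r)=M(0,r)$, the usual recurrence for the Narayana numbers reads
\begin{equation}\label{eq:nar}
M(N,k)=M(N-1,k)+\sum_{j=2}^{n-3}\sum_{r=0}^{k-1}M(j-3,r)\,M(n-j-3,k-1-r).
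\end{equation}

Given five vectors $a,b,c,d,e\in E$, the vector
$$
v=\br{b,c,d,e}a+\br{c,d,e,a}b+\br{d,e,a,b}c+\br{e,a,b,c}d+\br{a,b,c,d}e
$$
lies in $W$. Let $[a,b,c,d,e]\in S_{4,1}(W)$ be $v^4$ divided by the product of the five displayed coefficients.

A {\it polygon} is a sequence $(y_1,\ldots,y_s)$ of vectors in $E$, with $s\geq3$. It is {\it general} if the vectors $z(y_i)$ are general. Its amplitude $A=\sum_kA_k\in\bigoplus_kS_{4,k}(W)$ is $1$ for $s\le4$, and is otherwise given by
\begin{equation}\label{eq:bcfw}
\begin{split}
A(y_1,\ldots,y_s)={}&A(y_1,\ldots,y_{s-1})\\
&+\sum_{j=2}^{s-3}[y_1,y_j,y_{j+1},y_{s-1},y_s]\;A(y_1,\ldots,y_j,p)\,A(p,y_{j+1},\ldots,y_{s-1},h).
\end{split}
\end{equation}
In the $j$-th summand, $v=\sum v_iy_i$ is the vector attached to the five vertices shown, and
$$
p=v_jy_j+v_{j+1}y_{j+1},\qquad h=v_{s-1}y_{s-1}+v_sy_s.
$$
By induction, $A_k$ is unchanged by rescaling any $y_i$, and is a rational function of degree $-k$ in the brackets. We put $A_{n,k}(z)=A_k(e_1,\ldots,e_n)$.

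Each of the two smaller polygons in \eqref{eq:bcfw} is again general. To see this, work with the images in $\mathbb P^3$. The first polygon can be prescribed by taking $y_{j+1}$ on the line $(y_j\,p)$ and $y_s$ on the plane $(y_{s-1}\,y_1\,p)$. The second can be prescribed by taking $y_j$, $y_s$ and $y_1$ on the lines $(p\,y_{j+1})$, $(y_{s-1}\,h)$ and $(p\,h)$.

\begin{theorem}[\cite{BCFW,BHT,ACK}; see {\cite[Section 2.5]{ABCCT}} for this form]\label{thm:cyc}
The recursion \eqref{eq:bcfw} computes the color-ordered tree superamplitude divided by the MHV superamplitude. In particular, $A(y_1,\ldots,y_s)=A(y_2,\ldots,y_s,y_1)$.
\end{theorem}

In the physics literature, $C^4$ is written $\delta^{0|4k}(C\cdot\chi)$. The next three statements are known there in other forms. We derive them from \eqref{eq:bcfw} and cyclic symmetry.

\begin{lemma}\label{lem:poles}
The poles of $A(e_1,\ldots,e_n)$, as a function of $z$, are simple and lie on the divisors $\br{i,i+1,j,j+1}=0$. At a general point of the divisor $\br{n,1,j,j+1}=0$, where $2\le j\le n-3$, the residue is a nonzero multiple of
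\begin{equation}\label{eq:res}
A(e_1,\ldots,e_j,p)\;v^4\;A(p,e_{j+1},\ldots,e_n).
\end{equation}
Here $v\in W$ has support $\{n,1,j,j+1\}$, we have $p=v_je_j+v_{j+1}e_{j+1}$, and both polygons are general.
\end{lemma}
\begin{proof}
Replace $y_s$ by $y_s+ty_{s-1}$ in \eqref{eq:bcfw}. This leaves $v$, $p$ and $h$ unchanged, and the only coefficient of $v$ that changes is $v_{s-1}=\br{y_s,y_1,y_j,y_{j+1}}$. Now take $y_i=e_i$. The polar locus of $A(e_1,\ldots,e_{n-1})$, and that of $\br{n,1,j,j+1}$ times the $j$-th summand, are therefore invariant under adding multiples of column $n-1$ of $z$ to column $n$. So a polar divisor of $A$ that is not invariant is some $\br{n,1,j,j+1}=0$. The pole there is simple, and only the $j$-th summand contributes. On this divisor $v_{n-1}=0$, so $h$ is a multiple of $e_n$ and we obtain \eqref{eq:res}. Either polygon in \eqref{eq:res} can be prescribed, by placing the two missing endpoints of the chord on the appropriate lines through $p$.

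By cyclic symmetry the same argument applies to each pair of adjacent columns. These column operations generate $SL(n)$, which preserves no divisor in the space of $4\times n$ matrices when $n\ge5$. Thus there are no other poles.
\end{proof}

Every divisor $\br{i,i+1,j,j+1}=0$ is a rotation of one of those in \eqref{eq:res}.

\begin{proposition}\label{prop:support}
The functional $A_{n,k}$ vanishes on all nonplanar quartic monomials.
\end{proposition}
\begin{proof}
Let $U\subseteq S_{4,k}(E)$ be spanned by the tensors $(u_1\wedge\cdots\wedge u_k)^4$, where $u_1,\ldots,u_k$ are supported on the successive chords of some diagram. This space does not depend on $z$, and nonplanar monomials vanish on it. We show by induction on $n$ that $A_{n,k}\in U$.

The edges of the first polygon in \eqref{eq:res} correspond to the edges $\{n,1\},\{1,2\},\ldots,\{j,j+1\}$ of the $n$-gon. Those of the second correspond to $\{j,j+1\},\ldots,\{n,1\}$. Corresponding edges have the same span modulo $v$, because $p\equiv-v_ne_n-v_1e_1$. A diagram in each polygon, together with the chord supporting $v$, forms a diagram in the $n$-gon. By induction all residues of $A_{n,k}$ lie in $U$. Thus $A_{n,k}$ modulo $U$ is a polynomial in $z$. It has degree $-4k<0$, so it is zero.
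\end{proof}

\begin{lemma}\label{lem:limit}
Suppose that $y_1,\ldots,y_{s-1},y_*$ depend on $\epsilon$ and converge to a general sequence of vectors as $\epsilon\to0$. Let
$$
y_s=\beta y_1+\alpha y_{s-1}+\delta y_*,
$$
where $\alpha$ converges, $\beta$ has a nonzero limit, $\delta\ne0$ tends to $0$, and either $\alpha=0$ or $\delta/\alpha\to0$. Then $A(y_1,\ldots,y_s)$ is defined for small $\epsilon\neq0$ and has the same limit as $A(y_1,\ldots,y_{s-1})$.
\end{lemma}
\begin{proof}
Consider the $j$-th summand of \eqref{eq:bcfw}. The vector $v$ is $\delta$ times the vector attached to $y_1,y_j,y_{j+1},y_{s-1},y_*$. The coefficients $v_1$ and $v_s$ have nonzero limits, $v_j$ and $v_{j+1}$ have exact order $\delta$, and $\delta/v_{s-1}$ is bounded. So the first factor is $O(\delta)$. The vector $p/\delta$ converges to some $p_0$, and $h=v-p-v_1y_1$ converges to a nonzero multiple of $y_1$. The limiting polygons $(y_1,\ldots,y_j,p_0)$ and $(p_0,y_{j+1},\ldots,y_{s-1},y_1)$ are general, so the other two factors are bounded.
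\end{proof}

\section{Quadrics on a fiber}\label{sec:blocks}
In this section and the next, $z$ is general. For $r$-element sets $I=\{i_1<\cdots<i_r\}$ and $J=\{j_1<\cdots<j_r\}$, write $I\le J$ if $i_a\le j_a$ for all $a$. Write $I\ll J$ if $i_a+2\le j_a$ for all $a$.

\begin{lemma}\label{lem:basis}
Let $(y_1,\ldots,y_s)$ be a general polygon with linearly independent vertices, and let $F$ be the space of vectors $\sum\gamma_iy_i$ lying in $W$. Let $\Gamma_I$ denote the Pl\"ucker coordinates formed from the $\gamma_i$. The products $\Gamma_I\Gamma_J$, where $I\ll J$ are $r$-subsets of $[2,s-1]$, form a basis of the quadrics on $\Gr(r,F)$.
\end{lemma}
\begin{proof}
The space $F$ has a basis $f_2,\ldots,f_{s-3}$, where $f_i$ has support exactly $\{1,i,i+1,i+2,s\}$. Let $x_I$ be the Pl\"ucker coordinates in this basis. For $I,K\subseteq[2,s-3]$, the Cauchy--Binet formula shows that $\Gamma_I$ is a nonzero multiple of $x_I$ plus a combination of the $x_{I'}$ with $I'<I$. Likewise $\Gamma_{K+2}$ is a nonzero multiple of $x_K$ plus a combination of the $x_{K'}$ with $K'>K$. Hence the products $\Gamma_I\Gamma_{K+2}$ with $I\le K$ are triangular with respect to the standard monomials $x_Ix_K$, which form a basis \cite{Ful}.
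\end{proof}

Take the degree $k$ part of \eqref{eq:bcfw} for the polygon $(e_1,\ldots,e_n)$. It consists of the {\it deletion term} $A_k(e_1,\ldots,e_{n-1})$ and of {\it splitting terms} indexed by pairs $(r,j)$, where $r$ is the degree taken from the first small polygon. Define the {\it blocks}
$$
B_0=S_{2,k}(W_{[1,n-1]}),\qquad B_{r,j}=S_{2,r}(W_{[1,j+1]})\cdot v^2\cdot S_{2,k-1-r}(W_{[j,n]}),
$$
where $v\in W$ has support $\{1,j,j+1,n-1,n\}$. Each term lies in the tensor square of its block. We call these the terms and blocks {\it at the vertex $n$}. Rotation gives terms and blocks at each vertex, and the terms at any one vertex sum to $A_{n,k}$.

\begin{proposition}\label{prop:blocks}
\leavevmode
\begin{enumerate}
\item The space $S$ is the direct sum of the blocks at any one vertex.
\item Each term is a nondegenerate tensor on its block. In particular, $A_{n,k}:S^*\to S$ is invertible.
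\item If $x\in S_{4,k}(W)$ vanishes on all nonplanar quartic monomials, then $x$ is block diagonal with respect to the blocks at each vertex.
\end{enumerate}
\end{proposition}
\begin{proof}
We work at the vertex $n$, and construct quadratic monomials that are triangular with respect to the blocks. For $0\le r\le k-1$ and $1\le j\le n-1$, the {\it pattern} $(r,j)$ is the list consisting of
$$
r\text{ copies of }[1,j+1],\qquad\{1,j,j+1,n-1,n\},\qquad k-1-r\text{ copies of }\{1\}\cup[j,n].
$$
We order patterns lexicographically. If $I$ is a transversal of the pattern $(r,j)$, then counting gives
\begin{equation}\label{eq:ineq}
\begin{aligned}
1\notin I&\ \Longrightarrow\ i_r\le j+1\ \text{ and }\ i_{r+1}\ge j,\\
I\subseteq[2,n-2]&\ \Longrightarrow\ i_{r+1}\in\{j,j+1\}.
\end{aligned}
\end{equation}
The condition on $i_r$ is omitted when $r=0$. If $\Delta_I\Delta_J$ is nonzero on $B_{r,j}$, then $I$ and $J$ are transversals of the pattern $(r,j)$.

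Next, suppose that some support of a diagram contains $n$. We claim that the supports can be ordered so as to be contained in the sets of a pattern. Label the edge $\{i,i+1\}$ by $i\in[0,n-1]$. If there is a chord $(0,j)$, choose one with $j$ minimal. Otherwise choose a chord $(j,n-1)$ with $j$ minimal. The chosen chord has support in $\{1,j,j+1,n-1,n\}$. By minimality and the noncrossing condition, every other support lies in $[1,j+1]$ or in $\{1\}\cup[j,n]$. This proves the claim.

We now define three families of monomials $\Delta_I\Delta_J$. Below, $2\le j\le n-3$, singly primed sets have size $r$, and doubly primed sets have size $k-1-r$.
\begin{itemize}
\item $\cF_0$: the sets $I\ll J$ lie in $[2,n-2]$.
\item $\cF^-_{r,j}$: $I=I'\cup I''\cup\{n\}$ and $J=J'\cup\{j\}\cup J''$, where $I',J'\subseteq[2,j-1]$, and $J''\ll I''$ lie in $[j+1,n-1]$.
\item $\cF^+_{r,j}$: $I=I'\cup I''\cup\{n\}$ and $J=J'\cup\{j+1\}\cup J''$, where $I'\ll J'$ lie in $[2,j]$, and $I'',J''\subseteq[j+2,n-2]$.
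\end{itemize}
In each case $1\notin I$ and $J\subseteq[2,n-2]$. Suppose that $I$ and $J$ are both transversals of a pattern $(t,l)$. By \eqref{eq:ineq} we have
$$
j_{t+1}\in\{l,l+1\},\qquad i_t\le j_{t+1}+1,\qquad i_{t+1}\ge j_{t+1}-1.
$$
For $\cF_0$ the last inequality is impossible. For $\cF^-_{r,j}$ the middle one forces $t\le r$, and if $t=r$ then $l\le j$. For $\cF^+_{r,j}$ the last one forces $t\ge r$, and if $t=r$ then $l\ge j$. To summarize:
\begin{equation}\label{eq:tri}
\begin{gathered}
\cF_0\text{ fits no pattern},\\
\cF^-_{r,j}\text{ fits only patterns}\le(r,j),\qquad\cF^+_{r,j}\text{ fits only patterns}\ge(r,j).
\end{gathered}
\end{equation}
Also $\cF^\pm_{r,j}$ vanishes on $B_0$, since $n\in I$.

By Lemma \ref{lem:basis}, $\cF_0$ restricts to a basis of $B_0^*$. We claim that each of $\cF^-_{r,j}$ and $\cF^+_{r,j}$ pulls back to a spanning set of the dual of
\begin{equation}\label{eq:tensor}
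S_{2,r}(W_{[1,j+1]})\otimes S_{2,k-1-r}(W_{[j,n]}).
\end{equation}
Evaluate on $C'\wedge v\wedge C''$, where $C'\subseteq W_{[1,j+1]}$ and $C''\subseteq W_{[j,n]}$. Let $\Gamma'$ and $\Gamma''$ be the Pl\"ucker coordinates for the polygons $(e_1,\ldots,e_j,p)$ and $(p,e_{j+1},\ldots,e_{n-1},h)$, in which $e_i$ keeps the label $i$. Both $v$ and $C''$ vanish in the columns $[2,j-1]$, and both $v$ and $C'$ vanish in the columns $[j+2,n-2]$. Moreover $v$ agrees with $p$ in the columns $[2,n-2]$, and with $h$ in the columns $[j+2,n]$. Row reduction by $v$ therefore gives
$$
\Delta_I\Delta_J=
\begin{cases}
\pm v_jv_n\,(\Delta_{I'}\Delta_{J'})(C')\,(\Gamma''_{I''}\Gamma''_{J''})(C'')&\text{for }\cF^-_{r,j},\\
\pm v_{j+1}v_n\,(\Gamma'_{I'}\Gamma'_{J'})(C')\,(\Delta_{I''}\Delta_{J''})(C'')&\text{for }\cF^+_{r,j}.
\end{cases}
$$
The coordinates $c_2,\ldots,c_{j-1}$ span the dual of $W_{[1,j+1]}$, and $c_{j+2},\ldots,c_{n-2}$ span the dual of $W_{[j,n]}$. The claim now follows from Lemma \ref{lem:basis}.

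Thus $B_{r,j}$ is isomorphic to \eqref{eq:tensor}, and by \eqref{eq:tri} the sum of the blocks is direct. By \eqref{eq:nar} this sum is $S$, which proves (1). Under the isomorphism with \eqref{eq:tensor}, a splitting term is a nonzero multiple of the tensor product of two smaller amplitudes. So (2) follows by induction.

For (3), decompose $S^*$ dually to (1). We have shown that $\cF_0$ spans $B_0^*$. We have also shown that, for any index $\kappa=(r,j)$, the families $\cF^-_\lambda$ with $\lambda\le\kappa$ span $\bigoplus_{\lambda\le\kappa}B_\lambda^*$, and the families $\cF^+_\mu$ with $\mu>\kappa$ span $\bigoplus_{\mu>\kappa}B_\mu^*$. Consider a monomial in $\cF_0\cdot\cF^-_\lambda$, or in $\cF^-_\lambda\cdot\cF^+_\mu$ with $\lambda<\mu$. If its four index sets were transversals of one diagram, then some support would contain $n$, so they would be transversals of one pattern. This contradicts \eqref{eq:tri}. Hence these monomials are nonplanar, and $x$ pairs distinct summands of $S^*$ to zero.
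\end{proof}

\section{Endomorphisms preserving the blocks}
This section proves the following statement.

\begin{proposition}\label{prop:scalar}
For general $z$, an endomorphism of $S$ that preserves every block at every vertex is a scalar.
\end{proposition}

There is nothing to prove if $k=0$ or $k=N$, so we assume $0<k<N$. We argue by induction on $n$, using a degeneration and a duality.

\begin{lemma}\label{lem:delete}
Assume Proposition \ref{prop:scalar} for $n-1$. For general $z$, an endomorphism $T$ that preserves all blocks acts as a scalar on $S_{2,k}(W\cap\ker c_a)$, for each $a$.
\end{lemma}
\begin{proof}
By rotation it is enough to treat $B_0$. Write $A=A_{n,k}$ and $T'=A^{-1}TA$. A term $\tau$ at any vertex equals $\pi A$, where $\pi$ is the projection to its block along the other blocks at that vertex. Since $T$ commutes with $\pi$, we have $T\tau=\tau T'$.

Let $P:S\to B_0$ be the projection at the vertex $n$, and let $T_0=T|_{B_0}$. The image of $P^*$ is $A^{-1}(B_0)$, so $T'P^*=P^*T_0'$ for some endomorphism $T_0'$ of $B_0^*$. It follows that
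\begin{equation}\label{eq:system}
T_0\,(P\tau P^*)=(P\tau P^*)\,T_0'\qquad\text{for all terms $\tau$ at all vertices.}
\end{equation}
We show that this linear system in $(T_0,T_0')$ has only scalar solutions.

Keep $z$ fixed, and replace the vertex $e_n$ by a general vector $y$ in the span of $e_{n-1},e_n,e_1$. This changes neither $B_0$ nor the coordinates $c_2,\ldots,c_{n-2}$. Since $\ker P$ is cut out by $\cF_0$, it does not change $P$. The resulting polygons are general, so it suffices to treat \eqref{eq:system} for general $y$. The rank of a linear system can only drop when its equations are rescaled and specialized. We specialize along
$$
y=e_1+\epsilon w,\qquad w=e_{n-1}+\epsilon e_n,\qquad\epsilon\to0.
$$

We claim that every splitting term of $(e_1,\ldots,e_{n-1})$ is a limit of multiples of a splitting term of $(e_1,\ldots,e_{n-1},y)$. A splitting term is given by a vertex $a$, an edge $\{j,j+1\}$ disjoint from $a$ and its neighbors, and a degree $r$. We keep these data, except that the edge $(e_{n-1},e_1)$ is replaced by $(e_{n-1},y)$. There are four cases. In each, $y$ is a vertex of one small polygon, and we remove it by cyclic symmetry and Lemma \ref{lem:limit}.

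\begin{enumerate}
\item Suppose $a\ne1,n-1$ and the edge is not $(e_{n-1},e_1)$. The five vertices are unchanged, and $y$ is inserted between $e_{n-1}$ and $e_1$ in one small polygon. Apply Lemma \ref{lem:limit} with $y_*=e_n$.

\item Suppose the edge is $(e_{n-1},e_1)$. Since $y\to e_1$, the five vertices, $p$ and $h$ all converge to those of the desired term. The second polygon begins $(p,y,e_1,\ldots)$, where $p=\lambda e_{n-1}+\mu y$ and $\lambda$ has a nonzero limit. Apply Lemma \ref{lem:limit} using
$$
(1+\epsilon\mu/\lambda)\,y=e_1+(\epsilon/\lambda)\,p+\epsilon^2e_n.
$$

\item Suppose $a=1$. The five vertices are $e_2,e_j,e_{j+1},y,e_1$. The vectors $v,p,h$ are $\epsilon$ times those for $e_2,e_j,e_{j+1},w,e_1$, and the latter converge to those of the desired term. Up to scaling, the second polygon ends $(\ldots,e_{n-1},y,h')$, where $h'=\lambda w+\mu e_1$ and $\lambda,\mu$ have nonzero limits. Apply Lemma \ref{lem:limit} using
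$$
y=h'/\mu+(\epsilon-\lambda/\mu)(e_{n-1}+\epsilon e_n).
$$

\item Suppose $a=n-1$. The five vertices $y,e_j,e_{j+1},e_{n-2},e_{n-1}$ converge to those of the desired term. The first polygon is $(y,e_1,\ldots,e_j,p)$. Apply Lemma \ref{lem:limit} with $\alpha=0$ and $y_*=w$. The limit of $(e_1,\ldots,e_j,p,w)$ is general, because $p$ can be prescribed by moving $e_{j+1}$ and $e_{n-2}$.
\end{enumerate}

This proves the claim. The deletion term at $y$ is $A_k(e_1,\ldots,e_{n-1})$ itself. Subtracting splitting terms from it gives the deletion terms of the $(n-1)$-gon. So the limiting system implies $T_0\tau=\tau T_0'$ for every term $\tau$ of the $(n-1)$-gon. Then $T_0$ preserves the image of each $\tau$, which is its block by Proposition \ref{prop:blocks}(2). By hypothesis $T_0$ is a scalar. Since $A_k(e_1,\ldots,e_{n-1})$ is invertible, $T_0'$ is the same scalar. Thus for general $y$ the solution space of \eqref{eq:system} has dimension at most one, and it contains the scalars.
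\end{proof}

The next lemma is a form of parity duality; compare \cite{GL}. The blocks depend only on $W$ and on the lines spanned by $c_1,\ldots,c_n$ in $W^*$. Let $u_a$ span $W_{[a,a+4]}$. The {\it dual configuration} is the space $W^*$ with the coordinates $c_i^\vee=u_{-1-i}$.

\begin{lemma}\label{lem:dual}
The dual of a general configuration is general. The isomorphism $S_{2,k}(W)\simeq S_{2,N-k}(W^*)$ induced by $C\mapsto C^\perp$ takes the blocks at the vertex $a$ to the blocks at the vertex $-a$.
\end{lemma}
\begin{proof}
If $[a,b]$ has between $4$ and $n$ elements, then $W_{[a,b]}$ has basis $u_a,\ldots,u_{b-4}$. Hence
\begin{equation}\label{eq:perp}
(W^*)_{[a,b]}=(W_{[-a,n+2-b]})^\perp.
\end{equation}
In particular $(W^*)_{[a,a+4]}$ is spanned by $c_{-1-a}$. So dualizing twice recovers the original configuration, and duality is birational.

By rotation it remains to treat the vertex $n$. The block with $j=2$ is spanned by the $C^2$ with $u_{-1}\in C$, and $B_0$ is spanned by those with $C\subseteq\ker c_0$. These two blocks are exchanged.

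For $3\le j\le n-3$ put
$$
L=W_{[1,j+1]},\qquad L'=W_{[-1,j+1]},\qquad Q=W_{[j,n+1]}.
$$
Then $L'\cap Q=\C v$. The block $B_{r,j}$ is spanned by the $C^2$ for which $C$ is the sum of an $r$-plane in $L$ and a subspace of $Q$ containing $L'\cap Q$. By \eqref{eq:perp}, the corresponding triple for the dual configuration and the index $n-j$ is $(L'^\perp,L^\perp,Q^\perp)$. Counting dimensions, we can write
$$
W=L\oplus\C u\oplus\C v\oplus Q_0,\qquad L'=L\oplus\C u\oplus\C v,\qquad Q=\C v\oplus Q_0.
$$
In the dual decomposition, $L'^\perp=Q_0^*$, $Q^\perp=L^*\oplus\C u^*$ and $L^\perp\cap Q^\perp=\C u^*$. Let $C=C'\oplus\C v\oplus C''$ with $C'\subseteq L$ and $C''\subseteq Q_0$. Then $C^\perp$ is the sum of $\C u^*$ and the annihilators of $C'$ in $L^*$ and of $C''$ in $Q_0^*$. These are exactly the planes defining a block of the dual configuration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scalar}]
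By Lemma \ref{lem:dual} we may assume $2k\le N$. Let $H_a=W\cap\ker c_a$. By Lemma \ref{lem:delete}, $T$ is a scalar on each $S_{2,k}(H_a)$. If $(N,k)=(2,1)$, these are six lines in a three-dimensional space, any three of which are independent, so $T$ is a scalar. Otherwise $k\le N-2$. Then any two of the subspaces meet in the nonzero space $S_{2,k}(H_a\cap H_b)$, and the scalars agree.

It remains to show that these subspaces span $S$. Let $q$ be a quadric vanishing on every $\Gr(k,H_a)$. Use $c_1,\ldots,c_N$ as coordinates on $W$, and decompose $q$ under the diagonal torus. Every weight that occurs has $N$ positive entries, with sum $2k\le N$. So either $q=0$, or $N=2k$ and $q$ has weight $(1,\ldots,1)$. In the second case $q$ vanishes on $\Gr(k,H)$ for every $H$ in the torus orbit of $H_{N+1}$. This orbit is dense in the space of hyperplanes, so again $q=0$.
\end{proof}

\section{Amplituhedron forms and Stanley--Reisner rings}
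\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A multiple of a nonplanar monomial by a Pl\"ucker coordinate is nonplanar. So the dual of the degree four part of $R_{n,k}(z)$ consists of the $x\in S_{4,k}(W)$ that vanish on nonplanar quartic monomials. It contains $A_{n,k}$ by Proposition \ref{prop:support}. For any such $x$, Proposition \ref{prop:blocks} shows that $xA_{n,k}^{-1}$ is defined and preserves all blocks. By Proposition \ref{prop:scalar}, $x$ is a multiple of $A_{n,k}$.

We now check \eqref{eq:norm}. If $n\ge k+5$, then $\Delta_{[2,k+1]}\Delta_{[4,k+3]}$ belongs to $\cF_0$, so only the deletion term contributes. We may therefore assume $n=k+4$. Let $C$ be the contraction of $e_1\wedge\cdots\wedge e_n$ with the four rows of $z$, and let $D=\prod_{i=1}^n\br{i,i+1,i+2,i+3}$. We use the familiar formula
$$
A_{n,n-4}=C^4/D.
$$
For $n=5$ this is the definition. For $n>5$ only $j=2$ contributes to \eqref{eq:bcfw}. Let $C'$ and $D'$ be the analogous quantities for the polygon $(p,e_3,\ldots,e_{n-1},h)$. From $v=v_1e_1+p+h$ we obtain
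$$
v\wedge C'=\pm v_1v_2v_n\,C,\qquad D'=\frac{(v_1v_2v_n)^3}{v_3v_{n-1}}\,D,
$$
and the formula follows by induction.

Up to a sign independent of $a$, we have
$$
\Delta_{[a,a+k-1]}(C)=(-1)^{(a-1)(n-1)}\br{a+k,a+k+1,a+k+2,a+k+3}.
$$
Multiplying over $a=1,2,3,4$ and dividing by $D$ gives \eqref{eq:norm}.
\end{proof}

\subsection{Determinant and inverse of $A_{n,k}$}
We now let $W$ vary in $\Gr(N,n)$. Let $\cW$ be the tautological bundle and let $\cS=S_{2,k}(\cW)$. The brackets are sections of $\cO(1)=\det\cW^*$, and $A_{n,k}$ is a rational map of bundles $\cS^*\to\cS(-k)$. For a chord formed by disjoint edges $\{i,i+1\}$ and $\{j,j+1\}$, with $2\le j-i\le n-2$, put
$$
\rho_{ij}=\sum_{r=0}^{k-1}M(j-i-3,r)\,M(n-j+i-3,k-1-r).
$$
At a general point of the divisor $\br{i,i+1,j,j+1}=0$, the space $W$ contains a vector $v$ supported on the chord. Call a $k$-plane in $W$ {\it split} if it is spanned by $v$ together with vectors each of which lies in $W_{[i,j+1]}$ or $W_{[j,i+n+1]}$. The following is a precise form of Theorem \ref{thm:inverse}.

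\begin{theorem}\label{thm:det}
\leavevmode
\begin{enumerate}
\item There is a constant $c\ne0$ such that
$$
\det A_{n,k}=c\prod\br{i,i+1,j,j+1}^{-\rho_{ij}},
$$
where the product is over the chords with disjoint edges.
\item The inverse $G=A_{n,k}^{-1}$ is a global section of $\cS^*\otimes\cS^*(k)$. Thus $G(C^2,D^2)$, for $k$-planes $C,D\subseteq W$, is given by a polynomial of degree two in the Pl\"ucker coordinates of each of $C$ and $D$, and of degree $k$ in the brackets.
\item Up to a constant, $G$ is the only such section with $G(C^2,\cdot)=0$ for every split plane $C$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $A=A_{n,k}$ and $M=M(N,k)$. We have $\det\cS=\cO(-d)$, where $d=2kM/N$ is the total number of occurrences of the letter $N$ in the tableaux counted by $M$. Count the tableaux containing $N$, and then those containing it twice. Together with \eqref{eq:nar}, this gives
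$$
d=M(N,k)-M(N-1,k)+M(N-1,k-1)=\sum_{j=2}^{n-2}\rho_{0j}.
$$
Each chord has two edges, so the sum of all the $\rho_{ij}$ is $nd/2=2d+kM$.

By Proposition \ref{prop:blocks}(2), $\det A$ is a nonzero rational section of $\cO(-2d-kM)$. Let $f=\br{i,i+1,j,j+1}$. By Lemma \ref{lem:poles}, $fA$ is regular at a general point of $f=0$. Its image there lies in the span $K$ of the squares of the split planes, and $\dim K\le\rho_{ij}$. So $\det A$ has a pole of order at most $\rho_{ij}$ along $f=0$, and it has no poles away from these divisors. Therefore $\det A\cdot\prod\br{i,i+1,j,j+1}^{\rho_{ij}}$ is a nonzero regular function on $\Gr(N,n)$, which proves (1).

Now put $fA$ in Smith normal form over the local ring of the divisor $f=0$. At least $M-\rho_{ij}$ of the elementary divisors have positive valuation, and by (1) the valuations sum to $M-\rho_{ij}$. So exactly $\rho_{ij}$ of them have valuation $0$, and the rest have valuation $1$. It follows that $G=f(fA)^{-1}$ is regular along the divisor, and that the image of $fA$ on the divisor is all of $K$. Away from these divisors $A$ is regular and invertible. Hence $G$ is regular in codimension one, and so everywhere. By the Borel--Weil theorem, every section of a polynomial functor of $\cW^*$ comes from the same functor of $E^*$. This proves (2).

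The identity $G\circ(fA)=f\cdot{\rm id}$ shows that $G$ vanishes on $K$. Conversely, if a section $G'$ vanishes on $K$ for each chord, then $G'\circ A$ has no poles. It is thus a global endomorphism of $\cS^*$. The irreducible summands of $\cS\otimes\cS^*$ have highest weights with sum zero. By the Borel--Weil theorem, only the trivial summand has sections, and it occurs once. So $G'\circ A$ is a constant, proving (3).
\end{proof}

\begin{example}\label{ex:one}
For $k=1$ and $x,y\in W$ we have
$$
G(x^2,y^2)=\sum_{a<b<c<d}\br{a,b,c,d}\,x_ay_bx_cy_d.
$$
To check this, fix $b$ and $d$ and use $z(x)=0$ to rewrite the sum as
$$
\sum_{2\le b<c<d<a}\br{b,c,d,a}\,y_bx_cy_dx_a.
$$
The terms with $b=1$ would add up to zero, so the sum is symmetric in $x$ and $y$. Now $A_{n,1}=\sum[e_1,e_i,e_{i+1},e_j,e_{j+1}]$, summed over $2\le i$ and $i+2\le j\le n-1$. Let $x$ and $y$ be the vectors attached to $(i,j)$ and $(i',j')$. The second expression vanishes unless $i'\le i$ and $j'\le j$, so by symmetry it vanishes unless $x=y$. For $x=y$ it is the product of the five coefficients of $x$, as required.
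\end{example}

\subsection{Application to the amplituhedron}
Let $H_{n,k}(z)$ be the quotient of $R_{n,k}(z)$ by the largest homogeneous ideal whose degree four part is killed by $A_{n,k}$. It is a Poincar\'e duality algebra with degree map $A_{n,k}$. For $k=1$, and $z$ coming from a rational interior point of a rational cyclic polytope, it is the cohomology ring of the toric variety of the dual polytope.

\begin{corollary}\label{cor:betti}
Suppose that $\br{i,i+1,j,j+1}\ne0$ for all pairs of disjoint edges. Then the graded pieces of $H_{n,k}(z)$ have dimensions
$$
1,\quad\binom{n-4}k,\quad M(n-4,k),\quad\binom{n-4}k,\quad1.
$$
If $z$ is general and $k<n-4$, then $R_{n,k}(z)\to H_{n,k}(z)$ is an isomorphism in every degree except possibly three.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:det}(1), no nonzero quadric on $\Gr(k,W)$ vanishes in $H_{n,k}(z)$. Taking squares, no nonzero linear form does either. Poincar\'e duality gives the first statement.

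For the second, by Theorem \ref{thm:main} it remains to show that $R_{n,k}(z)$ vanishes in degree five. Let $x$ be a functional on that degree. For each linear form $\lambda$ we have $x(\lambda\,\cdot)=\mu(\lambda)A_{n,k}$, where $\mu$ is linear. Since $0<k<N$, there is a $\lambda_0\ne0$ with $\mu(\lambda_0)=0$. Then $\mu(\lambda)A_{n,k}(\lambda_0\,\cdot)=x(\lambda\lambda_0\,\cdot)=0$ for all $\lambda$. As $\lambda_0$ is nonzero in $H_{n,k}(z)$, we get $\mu=0$ and $x=0$.
\end{proof}

Now take $Y\in\Gr(k,k+4)$ and let $z$ be $Z$ modulo $Y$, so that $W=Z^{-1}(Y)$. For positive $Z$, the hypothesis of Corollary \ref{cor:betti} holds at every interior point of the amplituhedron \cite{ELT}. The fiber $\Gr(k,W)$ carries a distinguished linear form
$$
\phi_Y(C)=\det(Z:C\to Y),
$$
which cuts out the locus where $Z_\Gr$ is undefined. The quantity $A_{n,k}(\phi_Y^4)$ naturally lies in $(\det Y)^4\otimes(\det\C^{k+4}/Y)^{-k}$, the canonical line of $\Gr(k,k+4)$ at $Y$. In the dictionary of \cite{AT} between superamplitudes and forms, it is the value of the amplituhedron form at $Y$. Theorem \ref{thm:main} therefore says that, at a general point $Y$, {\it the amplituhedron form is the degree of $\phi_Y^4$ in the ring $R_{n,k}(z)$}, normalized by \eqref{eq:norm}. For $k=1$ this is the formula for the volume of the dual polytope as a self-intersection number.

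\section{Some further directions}\label{sec:other}
\subsection{Cubic relations and non-generic $z$}
Our argument says nothing about $R_{n,k}(z)$ in degree three, and it proves uniqueness only for general $z$.

\begin{problem}
Let $k<n-4$. Is $R_{n,k}(z)=H_{n,k}(z)$ whenever $\br{i,i+1,j,j+1}\neq0$ for all pairs of disjoint edges?
\end{problem}

\subsection{The inverse amplitude}
Theorem \ref{thm:det} determines the polynomial $G$, but we have a closed formula only in the case of Example \ref{ex:one}.

\begin{problem}
Give a combinatorial formula for $G$ for all $k$.
\end{problem}

The real form $A_{n,k}$ is nondegenerate throughout the interior of the amplituhedron. For $k=1$ its signature is given by the Hodge--Riemann relations for simple polytopes \cite{Tim}.

\begin{problem}
Find the analogue of the Hodge--Riemann relations for $H_{n,k}(z)$.
\end{problem}

\end{document}
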